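\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\na}{\nabla}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\fn}{\mathfrak n}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\Mod}{\mathrm{Mod}}

\begin{document}

\title[Classification of multi-bubble solutions to NLS]{On classification of multi-bubble blow-up solutions and multi-solitons to $L^2$-critical nonlinear Schr\"odinger equations}
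\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $L^2$ solutions to the focusing $L^2$-critical nonlinear Schr\"odinger equation in $\R^d$, $d\ge1$, which approach in $L^2$ a sum of $K$ well separated ground states with comparable scales and otherwise arbitrary time-dependent parameters. For $d\le4$ we prove that every such solution is one of Merle's multi-bubble blow-up solutions or multi-solitons. The same holds for $d\ge5$ if the scales do not degenerate along some sequence of times. In particular, in every dimension and for all frequencies, multi-bubble blow-up solutions and multi-solitons are unique under mere $L^2$ convergence, with no rate and no finite energy assumption. The proof rests on a convexity property of the $\ell^4$ norm of the scales, on conserved quadratic forms of the linearized flow in $L^2$ and, for $d\ge5$, on a dispersive decoupling of the bubbles.
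\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and formulation of main results}

\subsection{Introduction}
This paper deals with the focusing $L^2$-critical equation
\begin{equation}\label{NLS}
i\partial_tu+\Delta u+f(u)=0,\qquad f(u):=|u|^{\frac4d}u,\tag{NLS}
\end{equation}
in $\R^d$, $d\ge1$. Set $p:=2+\frac4d$. A \emph{solution} on an interval $I$ always means a function in $C(I;L^2)\cap L^p_{loc}(I;L^p)$ which satisfies Duhamel's formula. This is the class in which \eqref{NLS} is locally well-posed in $L^2$, see \cite{C03}. The mass is conserved, and for $H^1$ solutions so is the energy $E(u)=\frac12\int|\na u|^2-\int F(u)$, where $F(u):=|u|^p/p$. Let $Q$ be the ground state, that is, the positive radial $H^1$ solution to $\Delta Q-Q+f(Q)=0$. It generates the solitary waves
\begin{equation}\label{Wk}
W_k(t,x)=\omega_k^{-\frac d2}Q\Big(\frac{x-v_kt-\xi_k}{\omega_k}\Big)
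e^{i(\frac12v_k\cdot x-\frac14|v_k|^2t+\omega_k^{-2}t+\vartheta_k)},
\end{equation}
where $\omega_k>0$, $v_k,\xi_k\in\R^d$, $\vartheta_k\in\R$. The pseudo-conformal transformation
\[
P_Tu(t,x)=(T-t)^{-\frac d2}u\Big(\frac1{T-t},\frac x{T-t}\Big)e^{-\frac{i|x|^2}{4(T-t)}}
\]
maps solutions to solutions. It turns $W_k$ into a solution blowing up at time $T$ at $x_k=v_k$:
\begin{equation}\label{Sk}
S_k(t,x)=(\omega_k(T-t))^{-\frac d2}Q\Big(\frac{x-x_k-(T-t)\xi_k}{\omega_k(T-t)}\Big)
e^{-\frac{i|x-x_k|^2}{4(T-t)}+\frac i{\omega_k^2(T-t)}+i\vartheta_k}.
\end{equation}

For a single bubble these solutions are rigid. Merle \cite{M93} showed that \eqref{Sk} lists all $H^1$ solutions with the mass of $Q$ which blow up in finite time. Rapha\"el and Szeftel \cite{RS11} developed a modulation approach to such results, and Dodson \cite{D23,D24} classified the non-scattering $L^2$ solutions with this mass for $d\le15$.

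Solutions asymptotic to $\sum_{k=1}^KS_k$ or $\sum_{k=1}^KW_k$ were constructed by Merle \cite{M90}; see \cite{MM06,CMM11} for other powers. Their uniqueness is known for the subcritical and critical gKdV equations \cite{Ma05}, and was posed as a problem for NLS in \cite{Ma18}. The published results known to us require a convergence rate. C\^ote and Friederich \cite{CF21} treat multi-solitons converging in $H^1$ like $t^{-N}$ with $N$ large, and Su and Zhang \cite{SZ} treat blow-up solutions converging in $H^1$ like $(T-t)^{3+}$. See \cite{RSZ24} for solutions with a regular residue.

The closest work is that of Cao, Su and Zhang \cite{CSZ}. They take $d\in\{1,2\}$ and $\xi_k=0$, and assume that the $\omega_k$ are close to each other or that the $x_k$ are far apart. Their main theorem gives uniqueness among $H^1$ solutions $v$ for which $\tilde R=v-\sum S_k$ satisfies, for some $\zeta>0$,
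\begin{equation}\label{CSZcond}
\|\tilde R\|_{L^2}+(T-t)\|\na\tilde R\|_{L^2}=o(1),\qquad
\frac1{T-t}\int_t^T\frac1{T-s}\int_s^T\|\tilde R\|_{H^1}^2\,dr\,ds=O((T-t)^\zeta).
\end{equation}
They deduce the uniqueness of multi-solitons with rate $t^{-2-}$ in $H^1$, or, for nonzero speeds, $t^{-\frac12-}$ in $\Sigma=\{u\in H^1:xu\in L^2\}$.

We show that $\|\tilde R\|_{L^2}=o(1)$ alone suffices, for $L^2$ solutions, in all dimensions and for all parameters. This follows from a classification theorem, in which the bubbles are not assumed to follow the laws \eqref{Wk} or \eqref{Sk}.

\medskip\noindent\textbf{Notations.}
We write $\|\cdot\|$ for the $L^2$ norm, $(g,h)=\mathrm{Re}\int g\bar h$, $\cS=i\partial_t+\Delta$ and $\Lambda=\frac d2+y\cdot\na$. Operators are real-linear, and $f',f''$ are real derivatives. A dot stands for $d/dt$, and $a\sim b$ means $a\lesssim b\lesssim a$. The constants $c,C>0$ may vary.

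\subsection{Formulation of main results}
We first fix the solutions which appear in the classification.

\begin{proposition}\label{Prop-Merle}
Let $d\ge1$ and $W=\sum_{k=1}^KW_k$ with distinct speeds $v_k$. There is a solution $u_W$, defined for large $t$, with $\|u_W(t)-W(t)\|_\Sigma\lesssim e^{-ct}$. Any solution $u$ with $\|u(t)-W(t)\|\lesssim e^{-\delta t}$ for some $\delta>0$ coincides with $u_W$.
\end{proposition}

The existence goes back to \cite{M90}, and for $d\le2$ uniqueness in the exponential $H^1$ class is contained in \cite{CF21}. We include a short proof valid for all $d$.

A solution $u$ on $[T_0,T)$, $T\le\infty$, is called a \emph{pure $K$-bubble solution with comparable scales} if there are functions $\la_k(t)>0$, $\alpha_k(t),\beta_k(t)\in\R^d$, $\theta_k(t)\in\R$ such that $\la_j\sim\la_k$ for all $j,k$ and
\begin{equation}\label{pure}
\lim_{t\to T}\Big\|u(t)-\sum_{k=1}^K\la_k^{-\frac d2}Q\Big(\frac{x-\alpha_k}{\la_k}\Big)
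e^{i\beta_k\cdot\frac{x-\alpha_k}{\la_k}+i\theta_k}\Big\|=0 .
\end{equation}
No regularity, bound or convergence is required of these functions. We consider two regimes.

\smallskip
\textbf{Case (I).} $T<\infty$, $\la_1(t)\to0$, and $\liminf_{t\to T}|\alpha_j-\alpha_k|>0$ for $j\ne k$.

\textbf{Case (II).} $T=\infty$, and for $j\neq k$,
\begin{equation}\label{sep}
\lim_{t\to\infty}\frac{|\alpha_j-\alpha_k|}{\la_1\,(\log t+|\log\la_1|)}=\infty .
\end{equation}

\begin{theorem}[Classification of blow-up solutions]\label{Thm-I}
Let $d,K\ge1$, and let $v$ be a pure $K$-bubble solution with comparable scales in Case {\rm(I)}. If $d\ge5$, assume also that $\limsup_{t\to T}\la_1(t)/(T-t)>0$. Then $v=P_Tu_W$ for a sum $W$ of $K$ solitary waves with distinct speeds. In particular, $\|v(t)-\sum S_k(t)\|_\Sigma\lesssim e^{-c/(T-t)}$.
\end{theorem}

\begin{theorem}[Classification of global solutions]\label{Thm-II}
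Let $d,K\ge1$, and let $u$ be a pure $K$-bubble solution with comparable scales in Case {\rm(II)}. If $d\ge5$, assume also that $\limsup_{t\to\infty}\la_1(t)>0$. Then $u=u_W$ for a sum $W$ of $K$ solitary waves with distinct speeds.
\end{theorem}

The first consequence contains all the uniqueness theorems of \cite{CSZ}.

\begin{corollary}[Uniqueness in $L^2$]\label{Cor-uniq}
Let $d,K\ge1$, let $\omega_k,\xi_k,\vartheta_k$ be arbitrary, and let the points $x_k=v_k$ be distinct. There is exactly one solution $v$ such that $\|v(t)-\sum S_k(t)\|\to0$ as $t\to T$, and exactly one solution $u$ such that $\|u(t)-\sum W_k(t)\|\to0$ as $t\to\infty$.
\end{corollary}

The second one is a $K$-point version of the theorem of \cite{M93}, in which no profile is assumed.

\begin{corollary}\label{Cor-H1}
Let $v\in C([T_0,T);H^1)$, $T<\infty$, be a solution with $\|v\|^2=K\|Q\|^2$ and $|v(t)|^2\rightharpoonup\|Q\|^2\sum_{k=1}^K\delta_{x_k}$ as $t\to T$. Assume that, for some disjoint balls $B(x_k,r)$, the $K$ quantities $\|\na v(t)\|_{L^2(B(x_k,r))}$ are comparable as $t\to T$. If $d\ge5$, assume also that $\liminf_{t\to T}(T-t)\|\na v(t)\|<\infty$. Then $v=P_Tu_W$ for some $W$ with speeds $x_1,\dots,x_K$.
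\end{corollary}

\begin{remark}
(i) For $d\le4$ no assumption is made on the blow-up rate or on the energy. Comparability in Corollary \ref{Cor-H1} is automatic if $v$ is invariant under a group of isometries acting transitively on $\{x_k\}$. For instance, for $d\le4$ all even $H^1$ solutions of mass $2\|Q\|^2$ which concentrate entirely at two points $\pm x_1\neq0$ are classified.

(ii) Martel and Rapha\"el \cite{MR18} constructed for $d=2$ global pure $K$-bubble solutions with $\la_k\sim1/\log t$ and $|\alpha_j-\alpha_k|\sim1$. Hence \eqref{sep} cannot be replaced by a positive lower bound on the quotient. Their pseudo-conformal images show that the separation in Case (I) cannot be dropped.

(iii) The full analogue of \cite{M93} would be Corollary \ref{Cor-H1} with neither comparability nor, for $d\ge5$, the rate condition. We do not prove this, and we do not know whether it is true. Corollary \ref{Cor-uniq} is not affected by these restrictions.
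\end{remark}

\subsection{Strategy of the proof}
Case (I) is reduced to Case (II) by $P_T$. Let $R$ be the remainder in the geometrical decomposition.

\textbf{Step 1.} Convexity of the scale. We start from two facts used in \cite{CSZ}: the local excess of mass drives $\la_k^3\ddot\la_k$, and these excesses have a negligible sum. They cancel in the second derivative of $(\sum\la_k^4)^{1/4}$, whatever the ratios $\la_j/\la_k$. The remaining quadratic form is positive on time average. This is an $L^2$ substitute for the localized virial estimate of \cite{RS11}; compare also \cite{D23,D24}. We obtain a weak integrated decay of $\|R\|$.

\textbf{Step 2.} Dimensions $d\le4$. The linearized flow conserves a form equal to $\|g\|^2$ plus a localized term, the quasi-particle number of Bogoliubov theory. These forms can be glued around the bubbles with no cut-off, which gives a conservation law with cubic error. A finite rank correction makes the cubic error small on average. This rules out $\la_k\to0$ and gives exponential decay.

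\textbf{Step 3.} Dimensions $d\ge5$. Now $f$ is too rough for Step 2. We prove that $R\in H^1$ and split $R$ into $K$ channels, in the spirit of charge transfer models \cite{RSS05}. A weighted dispersive estimate shows that the channels exchange almost no mass or energy, so that the coercivity of the energy applies to each of them separately.

No assumption on internal modes, resonances or embedded eigenvalues is used. Section \ref{S2} sets up the decomposition, Section \ref{S3} studies the functionals, and Section \ref{S4} upgrades the decay. The main results are proved in Section \ref{S5}. The linear estimates, which are independent of Sections \ref{S2}--\ref{S5}, are in the Appendix.

\section{Geometrical decomposition and modulation equations}\label{S2}

Put $V=f'(Q)$, $L=-\Delta+1-V$ and $\cL=-iL$. Thus $L$ acts as $L_+=-\Delta+1-(1+\frac4d)Q^{4/d}$ on real parts and as $L_-=-\Delta+1-Q^{4/d}$ on imaginary parts. We use the following classical facts, see \cite{W85}. There is a radial function $\rho$ such that
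\begin{equation}\label{alg}
\begin{gathered}
L_+\na Q=0,\quad L_+\Lambda Q=-2Q,\quad L_+\rho=-|y|^2Q,\\
L_-Q=0,\quad L_-(yQ)=-2\na Q,\quad L_-(|y|^2Q)=-4\Lambda Q.
\end{gathered}
\end{equation}
Let $\cN$ be the real span of $iQ,\Lambda Q,i|y|^2Q,\rho,\partial_jQ,iy_jQ$, and $X=(i\cN)^\perp$. Then $L^2=X\oplus\cN$, the projection $\Pi$ onto $X$ commutes with $\cL$, $\cL^4=0$ on $\cN$, and
\begin{equation}\label{coer}
(Lg,g)\ge c\|g\|_{H^1}^2,\qquad g\in X\cap H^1.
\end{equation}
Each derivative of an element of $\cN$ is $O(\jp y^CQ)$, and $Q\lesssim e^{-|y|}$. We also set
\begin{gather*}
N(z)=f(Q+z)-f(Q)-Vz,\qquad N_2(z)=\tfrac12f''(Q)[z,z],\\
\cQ(z)=(N_2(z),\Lambda Q)=\big(Vz+\tfrac12(y\cdot\na V)z,z\big).
\end{gather*}

\subsection{Geometrical decomposition}
In this section $u$ is a pure $K$-bubble solution with comparable scales in Case (I) or (II), and $t$ is close to $T$. The unitary operators
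\[
\cT g(x)=\la^{-\frac d2}e^{i\theta}\big(e^{i\beta\cdot y-\frac i4\gamma|y|^2}g\big)\Big(\frac{x-\alpha}\la\Big)
\]
form a group. Let $\mathcal O=\{|y|^2Q,\,y_jQ,\,i\Lambda Q,\,i\partial_jQ,\,i\rho\}$.

\begin{lemma}\label{Lem-dec}
There are locally absolutely continuous parameters $(\la_k,\alpha_k,\beta_k,\gamma_k,\theta_k)$, which satisfy the same assumptions on scales and centers, such that $\gamma_k\to0$, $\|u-\sum\cT_kQ\|\to0$, and
\begin{equation}\label{orth}
z_k:=\cT_k^{-1}u-Q\ \text{ is orthogonal to }\mathcal O .
\end{equation}
\end{lemma}

\begin{proof}
Let $\tilde\cT_k$ be the operators given by \eqref{pure}, with $\gamma=0$. Then $\tilde\cT_k^{-1}u\rightharpoonup Q$. Hence the map $\cT\mapsto((\tilde\cT_k^{-1}u,\cT\psi)-(Q,\psi))_{\psi\in\mathcal O}$ converges in $C^1$, near the identity, to $\cT\mapsto((Q,\cT\psi-\psi))_\psi$. Up to nonzero factors, the Jacobian of the limit is the matrix of scalar products of $\mathcal O$ with $\Lambda Q,\partial_jQ,i|y|^2Q,iy_jQ,iQ$. It is triangular and invertible, since $(\Lambda Q,|y|^2Q)=2(Q,\rho)=-\|yQ\|^2$ and $(\partial_jQ,y_jQ)=-\frac12\|Q\|^2$. So the map has a unique zero $\cT$ near the identity, this zero tends to the identity, and we set $\cT_k=\tilde\cT_k\cT$. By local uniqueness and $u\in C(L^2)$, the $\cT_k(t)$ are continuous after relabeling. They are locally absolutely continuous because $u$ is so in a negative Sobolev space.
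\end{proof}

We set
\[
U_k=\cT_kQ,\quad U=\sum U_k,\quad R=u-U,\quad \ve_k=\cT_k^{-1}R,\quad a_k=(z_k,Q).
\]
Let $D=\min_{j\ne k}|\alpha_j-\alpha_k|/\la_1$, with $D=\infty$ if $K=1$. Let $B=\{|y|\le c_*D\}$, where $c_*$ is so small that the sets $\alpha_k+2\la_kB$ are disjoint. Define
\begin{equation}\label{iota}
\iota=\la_1\ \text{ in Case (I)},\qquad \iota=(t+\la_1^{-1})^{-30}\ \text{ in Case (II)},\qquad \eta=\|R\|+\iota .
\end{equation}
Then $\eta\to0$, and for every $c>0$ we have $e^{-cD}\le\iota^4$ near $T$. The function $z_k-\ve_k$ consists of the other bubbles. It is bounded in $L^2\cap L^\infty$, and it is $O(\iota^4)$ in these norms after restriction to $B$ or multiplication by $e^{-c|y|}$. This is used below without comment. The mass of $u$ is $K\|Q\|^2$, whence
\begin{equation}\label{mass}
2\sum_ka_k+\|R\|^2=O(\iota^4).
\end{equation}

\subsection{Modulation equations}
We omit the index $k$ when possible. A direct computation gives
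\begin{equation}\label{eq-z}
\la^2\partial_tz=\cL z+iN(z)-i\cM(Q+z),\qquad
\cM=im_1\Lambda+im_2\cdot\na-\tfrac14m_3|y|^2+m_4\cdot y+m_5,
\end{equation}
where
\begin{gather*}
m_1=\la\dot\la+\gamma,\qquad m_2=\la\dot\alpha-2\beta,\qquad
m_3=\la^2\dot\gamma+\gamma^2-2\gamma m_1=\la^3\tfrac d{dt}\tfrac\gamma\la-\gamma m_1,\\
m_4=\la^3\tfrac d{dt}\tfrac\beta\la+\tfrac\gamma2m_2,\qquad m_5=\la^2\dot\theta-1-|\beta|^2-\beta\cdot m_2 .
\end{gather*}
The operator $\cM$ is symmetric and $i\cM Q\in\cN$. Likewise
\begin{equation}\label{eq-R}
\cS R=G:=-f(U+R)+\sum_k\big(f(U_k)+\Psi_k\big),\qquad \Psi_k=\la_k^{-2}\cT_k\cM_kQ .
\end{equation}
Let $\Mod=\sum_l|m_l|$. Put $\fn=\eta^2$ if $d\ge4$, and $\fn=\eta^2+\sum_k\|\ve_k\|_{L^p}^p$ if $d\le3$.

\begin{lemma}\label{Lem-mod}
We have $|m_1|+|m_2|+|m_4|+\la^2|\dot a|\lesssim\fn$, and $m_3,m_5$ are fixed multiples of $a$ up to $O(\fn)$. Moreover, with $\mu=\frac14\|yQ\|^2$,
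\begin{equation}\label{m3}
\mu m_3=2a+(N(z),\Lambda Q)+O(|a|\eta+\fn\eta).
\end{equation}
\end{lemma}

\begin{proof}
Take the scalar product of \eqref{eq-z} with $\psi\in\mathcal O\cup\{Q\}$. By \eqref{alg} and \eqref{orth}, $(\cL z,\psi)$ equals $2a$ for $\psi=i\Lambda Q$ and vanishes otherwise. We have $|N(z)|\lesssim Q^{4/d-1}|z|^2$ for $d\ge4$, and $|N(z)|\lesssim|z|^2+|z|^{p-1}$ for $d\le3$. So $|(iN(z),\psi)|\lesssim\fn$. Also $|(i\cM z,\psi)|\lesssim\eta\,\Mod$. Finally, $(i\cM Q,Q)=0$, while for $\psi\in\mathcal O$ the numbers $(i\cM Q,\psi)$ are, in order,
\[
4\mu m_1,\quad \tfrac12\|Q\|^2m_{2,j},\quad \mu m_3,\quad -\tfrac12\|Q\|^2m_{4,j},\quad -2\mu m_5-\tfrac14(|y|^2Q,\rho)m_3 .
\]
Hence $\Mod\lesssim|a|+\fn$, and the claims follow since $|a|\lesssim\eta$.
\end{proof}

\subsection{Bounded intervals of rescaled time}
Let $\Gamma>0$ be a constant to be fixed in Theorem \ref{Thm-conv}, and define
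\[
\ell_k=(1-\Gamma a_k)\la_k,\qquad \ell=\Big(\sum_k\ell_k^4\Big)^{1/4},\qquad ds=\ell^{-2}dt .
\]
Since $a_k\to0$, we have $\ell\sim\la_k$ near $T$, with constants independent of $\Gamma$. Functions of $t$ are also viewed as functions of $s$.

\begin{lemma}\label{Lem-win}
We have $s\to\infty$ as $t\to T$. For fixed $A>0$ and large $s$, on $J=[s,s+A]$,
\[
\eta\sim_A\eta(s),\quad \|\ve_k\|_{L^p(J\times\R^d)}\lesssim_A\eta(s),\quad \int_J\fn\,ds\lesssim_A\eta(s)^2,\quad \la_k=(1+o(1))\la_k(s).
\]
Moreover, $\la_k^2=o(T-t)$ in Case {\rm(I)} and $\la_k^2=o(t)$ in Case {\rm(II)}.
\end{lemma}

\begin{proof}
On a compact $s$-interval $J$, let $r_J$ be the $L^p_{t,x}$ norm of $R$, which is comparable to $\|\ve_k\|_{L^p(J\times\R^d)}$. Apply the Strichartz estimates to \eqref{eq-R}, using $\|U\|_{L^\infty}^{4/d}\lesssim\ell^{-2}$ and Lemma \ref{Lem-mod}:
\[
\sup_J\|R\|+r_J\lesssim\inf_J\|R\|+\int_J\eta\,ds+r_J^{p-1}+r_J^p .
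\]
If $|J|\le A$, a continuity argument gives $r_J=o(1)$. Then $\int_J\fn=o(1)$, and the bound on $m_1$ shows that $\log\la_k$ varies by $o(1)$ on $J$. If $s$ stayed bounded, $\la_k$ would have a finite positive limit, which is impossible in both cases. An $s$-interval of length $A$ has $t$-length comparable to $A\la_k^2$, and $A$ is arbitrary; this gives the last assertion. In particular $\iota$ varies by a factor $1+o(1)$ on $J$. The other bounds follow from the displayed inequality on short subintervals.
\end{proof}

\begin{lemma}\label{Lem-comp}
Fix $A>0$ and $s_n\to\infty$, and set $g_{k,n}(\sigma)=\ve_k(s_n+\sigma)/\eta(s_n)$ for $\sigma\in[0,A]$. Along a subsequence the following holds.
\begin{enumerate}
\item[(i)] $g_{k,n}(\sigma)\rightharpoonup g_k(\sigma)$ in $L^2$ for each $\sigma$, and $g_{k,n}\to g_k$ in $L^r_{loc}([0,A]\times\R^d)$ for $r<p$.
\item[(ii)] $a_k/\eta(s_n)$ tends uniformly to a constant $a_k^*$, $\|g_k-\Pi g_k\|\lesssim|a_k^*|$, and $\Pi g_k(\sigma)=e^{c_k\sigma\cL}\Pi g_k(0)$ with $1\le c_k\lesssim1$.
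\item[(iii)] $\limsup_n\|1_B(g_{k,n}-g_k)\|_{L^p([0,A]\times\R^d)}\le C$, with $C$ independent of $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c_k=\lim(\ell/\la_k)^2(s_n)$. By \eqref{eq-z} and Lemmas \ref{Lem-mod} and \ref{Lem-win}, the $g_{k,n}$ are weakly equicontinuous up to $o(1)$. The terms $N(z)$ and $\cM z$ contribute $O(\eta^2)$ against test functions and elements of $i\cN$, and $\Pi(i\cM Q)=0$. This gives the weak convergence and (ii).

Use the symmetries of \eqref{NLS} to normalize $\la_k=1$ and $\alpha_k=\beta_k=\theta_k=0$ at $s_n$; call this the $k$-th frame. By Lemma \ref{Lem-mod}, in this frame $(\la_k,\alpha_k,\beta_k,\gamma_k,\theta_k)\to(1,0,0,0,c_k\sigma)$ uniformly. As $G/\eta(s_n)$ is bounded in $L^1L^2+L^{p'}_{t,x}$, Kato's local smoothing estimate bounds $g_{k,n}$ in $L^2H^{1/2}_{loc}$. Rellich's theorem and the $L^p$ bound give (i).

By (i) and Lemma \ref{Lem-mod}, $(\Psi_k-f'(U_k)R)/\eta(s_n)$ converges in $L^1L^2$ in the $k$-th frame. The rest of $G/\eta(s_n)$ tends to zero in $L^1L^2+L^{p'}_{t,x}$. So, up to $o(1)$ in $L^p_{t,x}$, the function $R/\eta(s_n)$ is the sum of a free wave of mass at most $1$ and of $K$ terms, the $k$-th of which converges in $L^p_{t,x}$ in the $k$-th frame. On $B$, therefore, $g_{k,n}-g_k$ is the free wave minus its weak limit, up to $o(1)$. Strichartz's inequality gives (iii).
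\end{proof}

\section{Convexity of the scale and action functionals}\label{S3}

Throughout Sections \ref{S3} and \ref{S4} we are in Case (II). We set
\[
Z(s)=\int_s^\infty\eta^2\,ds',\qquad \bar\eta(s)=\sup_{s'\ge s}\eta(s').
\]

\subsection{Convexity of the scale}

\begin{theorem}\label{Thm-conv}
We have $\iota\lesssim s^{-10}$ and $Z(s)\lesssim1/s$. If $\limsup_{t\to\infty}\la_1>0$, then $\la_k\sim1$ and $\int^\infty t\eta^2dt<\infty$.
\end{theorem}

\begin{proof}
\textbf{Step 1. A Riccati inequality.} Let $\pi_k=-(1-\Gamma a_k)\gamma_k/\la_k$. By Lemma \ref{Lem-mod} and $\gamma_k\to0$, we have $\dot\ell_k=\pi_k+O_\Gamma(\fn/\ell)$ and
\[
\mu\ell_k^3\dot\pi_k=-(1-\Gamma a_k)^4\mu m_3+o(\fn)=-2a_k+8\Gamma a_k^2-(N(z_k),\Lambda Q)+O(|a_k|\eta)+o(\fn),
\]
where the constant in $O(|a_k|\eta)$ does not depend on $\Gamma$. Put $P=\sum(\ell_k/\ell)^3\pi_k$, so that $\dot\ell=P+O_\Gamma(\fn/\ell)$. The function $(\ell_k)\mapsto\ell$ is convex with Hessian $O(1/\ell)$, and $\pi_k=o(1/\ell)$. Hence $\ell^3\dot P\ge\sum\ell_k^3\dot\pi_k-o(\fn)$. By \eqref{mass}, the function $\varpi=-\ell P=o(1)$ satisfies
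\begin{gather}
(\log\ell)_s=-\varpi+O_\Gamma(\fn),\label{logl}\\
-\mu(\varpi_s+\varpi^2)\ge\|R\|^2+\sum_k\big(8\Gamma a_k^2-(N(z_k),\Lambda Q)-C|a_k|\eta\big)-o(\fn).\label{ric0}
\end{gather}
Distinguishing $|z|\le Q/2$ from $|z|>Q/2$, we find
\[
|(N(z)-N_2(z))\Lambda Q|\lesssim e^{-c|y|}(|z|^{2+1/d}+|z|^p).
\]
So $(N(z_k),\Lambda Q)$ may be replaced by $\cQ(\ve_k)$, with an error whose integral over $J=[s,s+A]$ is $o(\eta(s)^2)$.

Take $A=A_0$ and $c_0$ from Lemma \ref{Lem-avg}. The limits in Lemma \ref{Lem-comp} satisfy
\[
\int_0^A\cQ(g_k)\le\int_0^A\big((1-c_0)\|g_k\|^2+C(a_k^*)^2\big).
\]
Also $\sum_k\|g_k(\sigma)\|^2\le\liminf_n\|R(s_n+\sigma)\|^2/\eta(s_n)^2$, because the sets $\alpha_k+\la_kB$ are disjoint. Since $s_n$ is arbitrary, Lemma \ref{Lem-comp}(i) and Fatou's lemma give
\[
\sum_k\int_J\cQ(\ve_k)\le\int_J\Big((1-c_0)\|R\|^2+C\sum_ka_k^2\Big)+o(\eta(s)^2).
\]
Fix $\Gamma$ large, average \eqref{ric0} over $J$, and use Jensen's inequality. For $\bar\varpi(s)=A^{-1}\int_s^{s+A}\varpi$ we get
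\begin{equation}\label{ric}
\bar\varpi_s+\bar\varpi^2+c\eta^2\le C\iota^2 .
\end{equation}

\textbf{Step 2. Integration.} We have $\int\iota^2ds=\int\iota^2\ell^{-2}dt<\infty$ and $\bar\varpi\to0$. So $\eta^2$ and $\fn$ are integrable in $s$, and by \eqref{logl}, $h:=\exp(-\int^s\bar\varpi)\sim\ell$. Let $d\tau=h^2ds$, so that $\tau\sim t$. Then, for large $\tau$,
\[
h_{\tau\tau}=-h^{-3}(\bar\varpi_s+\bar\varpi^2)\ge-\tau^{-4}h .
\]
The function $\phi=\tau\sin(1/\tau)$ solves $\phi''=-\tau^{-4}\phi$, so $h_\tau\phi-h\phi_\tau$ is nondecreasing. If it were ever positive, $h$ would grow at least linearly, contrary to $\ell^2=o(t)$. Thus $h/\phi$ is nonincreasing, and
\begin{equation}\label{mono}
\ell(t')\lesssim\ell(t)\quad\text{for }t'\ge t .
\end{equation}
It follows that $s\lesssim t\ell^{-2}\lesssim(t+\la_1^{-1})^3$, that is, $\iota\lesssim s^{-10}$.

Multiply \eqref{ric} by $\chi^2$, where $\chi$ vanishes before $s/2$, equals $1$ after $s$, and is affine in between. Since $2\chi\chi'\bar\varpi-\chi^2\bar\varpi^2\le\chi'^2$, integration gives $Z(s)\lesssim1/s$.

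If $\limsup\la_1>0$, then \eqref{mono} gives $\ell\sim1$. So $s\sim t$ and $\int^s\bar\varpi$ is bounded. By \eqref{ric}, $cZ(s)\le\bar\varpi(s)+Cs^{-19}$. Hence $Z$ is integrable, which is the last claim.
\end{proof}

\subsection{Action functionals}
Call a symmetric operator $\cK$ on $L^2$ \emph{admissible} if, with $\cA=1+\cK$,
\begin{enumerate}
\item[(a)] $e^{c\jp y}\cK e^{c\jp y}$ is bounded from $L^2$ to $H^1$ for some $c>0$;
\item[(b)] $\cA$ vanishes on $\cN$, and $(\cA g,g)$ is conserved by $e^{s\cL}$;
\item[(c)] $(\cA g,g)\ge c_{\cK}\|\Pi g\|^2$ for some $c_\cK>0$.
\end{enumerate}
Such operators are constructed in Lemmas \ref{Lem-K} and \ref{Lem-Kdelta}. Let $\kappa=\min\{1,\frac4d\}$ and
\[
I_k=2a_k-(\cK z_k,z_k).
\]

\begin{theorem}\label{Thm-act}
For admissible $\cK$ and large $t$,
\begin{gather}
\la_k^2\dot I_k=-2(\cA z_k,iN(z_k))+2(\cK z_k,i\cM_kz_k),\label{dI}\\
\eta^2\le C\sum_k|I_k|+C\iota^2,\label{Icoer}\\
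\int_s^{s+1}|\partial_sI_k|\lesssim\eta(s)^{2+\kappa},\qquad |I_k|\lesssim\bar\eta^\kappa Z,\label{Ibound}
\end{gather}
where the constant in \eqref{Icoer} depends on $\cK$ only through $c_\cK$.
\end{theorem}

\begin{proof}
By conservation of mass, $I+(\cA z,z)$ is constant. Formally, \eqref{dI} now follows from \eqref{eq-z}, (b) and the skew-symmetry of $i\cM$. To justify it, differentiate $2a-(\cK e^{\delta\Delta}z,e^{\delta\Delta}z)$, and use $(\cK g,\cL g)=-(g,iVg)$ for $g\in H^2$, which follows from (b). After this substitution at most one derivative falls on the range of $\cK$, and (a) allows $\delta\to0$. The result is \eqref{dI}, because $\mathrm{Im}(f(w)\bar w)=0$ gives
\begin{equation}\label{zN}
(z,iN(z))=-(Q,iN(z))-(z,iVz)=\int Q\,\mathrm{Im}z\,\Big(|Q+z|^{\frac4d}-Q^{\frac4d}-\tfrac4dQ^{\frac4d-1}\mathrm{Re}z\Big).
\end{equation}

The integrand in \eqref{zN} is $O(|z|^{2+\kappa}+|z|^p)$, and also $O(Q^\kappa(|z|^2+|z|^p))$. We use the first bound on $B$ and the second outside $B$. Next, $|N(z)|\lesssim|z|^{1+\kappa}+|z|^{p-1}$, and (a) gives $\|e^{c\jp y}\cK z\|_{H^1}\lesssim\eta$ and $|(\cK z,i\cM z)|\lesssim\eta^2\Mod$. Since $2+\kappa\le p$, H\"older's inequality and Lemma \ref{Lem-win} give the first estimate in \eqref{Ibound}. The second follows since $I_k\to0$.

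Finally let $\tilde\ve_k=1_B\ve_k$. By \eqref{mass}, (a), (c) and \eqref{orth}, there is $c\in(0,1)$ with
\[
-\sum I_k=\|R\|^2+\sum(\cK\tilde\ve_k,\tilde\ve_k)+O(\iota^4)\ge\|R\|^2-\sum\big((1-c)\|\tilde\ve_k\|^2+Ca_k^2\big)-O(\iota^4).
\]
Here $\sum\|\tilde\ve_k\|^2\le\|R\|^2$ and $a_k^2\lesssim\eta(|I_k|+\eta^2)$. This proves \eqref{Icoer}.
\end{proof}

\section{Upgradation to the exponential rate}\label{S4}

We shall use twice the following observation. If $\bar\eta^2\le C_0\bar\eta Z+\mathsf e^2$ with $\mathsf e\ge0$, and $4C_0^2sZ\le1$ for large $s$, then
\begin{equation}\label{ode}
\bar\eta\le C_0Z+\mathsf e,\qquad Z(s)\le2\int_s^\infty(s'/s)^{\frac12}\,\mathsf e(s')^2ds' .
\end{equation}
Indeed, the first bound is immediate. It gives $-Z_s\le Z/(2s)+2\mathsf e^2$, and we integrate $(s^{1/2}Z)_s$ up to infinity, where $s^{1/2}Z$ vanishes.

\subsection{Non-degeneracy of the scales for $d\le4$}

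\begin{proposition}\label{Prop-nondeg}
If $d\le4$, then $\limsup_{t\to\infty}\la_1>0$.
\end{proposition}

\begin{proof}
Here $\kappa=1$. By \eqref{Ibound}, $|a_k|\lesssim\bar\eta Z+\eta^2=o(\bar\eta)$. Let $\delta\in(0,1)$. From now on define $I_k$ with the operator $\cK_\delta$ of Lemma \ref{Lem-Kdelta}, and fix $A\ge\max\{A_\delta,1/\delta\}$. We claim that for large $s$,
\begin{equation}\label{claim}
|I_k(s+A)-I_k(s)|\le C\delta A\,\bar\eta(s)\eta(s)^2,
\end{equation}
with $C$ independent of $\delta$ and $A$.

It suffices to argue along a sequence as in Lemma \ref{Lem-comp}, with $g_{k,n}\to g_k$ almost everywhere. Integrate \eqref{dI} and divide by $\eta(s_n)^3$. The last term contributes $O_{\delta,A}(|a_k^*|)+o(1)$. In the other terms the region outside $B$ is negligible. The functions $\cK_\delta z_k/\eta(s_n)$ converge to $\cK_\delta g_k$ in $L^3\cap L^p$ of space-time, by (a). The functions $1_BN(z_k)/\eta(s_n)^2$ converge to $N_2(g_k)$ almost everywhere and, up to $o(1)$ in $L^{p'}$, weakly in $L^{3/2}$. So we can pass to the limit in the term containing $\cK_\delta$.

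The normalized integrand of \eqref{zN} also converges almost everywhere. For $d\le3$ it is $O(Q^{1/3}|g_{k,n}|^3)$ up to $o(1)$ in $L^1$, and its integral converges by Lemma \ref{Lem-comp}(i), because $3<p$. For $d=4$, up to $o(1)$ in $L^1$, it is $O(|g_k|^3+|g_{k,n}-g_k|^3)$ on $B$. By dominated convergence and Lemma \ref{Lem-comp}(iii), the error in passing to the limit is then at most a constant independent of $A$. Using Lemmas \ref{Lem-comp}(ii) and \ref{Lem-Kdelta}, we conclude that
\begin{align*}
\limsup_n\frac{|I_k(s_n+A)-I_k(s_n)|}{\eta(s_n)^3}
&\le2c_k\Big|\int_0^A(\cA_\delta g_k,iN_2(g_k))\Big|+C+C_{\delta,A}|a_k^*|\\
&\le C\delta A+C_{\delta,A}|a_k^*| .
\end{align*}
If $a_k^*\ne0$, then $\eta(s_n)=o(\bar\eta(s_n))$. In either case \eqref{claim} follows.

Sum \eqref{claim} over the times $s'+jA$, $j\ge0$, and average over $s'\in[s,s+A]$. Since $I_k(s')-I_k(s)=o(\eta(s)^2)$ by \eqref{Ibound}, we obtain $|I_k|\le C\delta\bar\eta Z+o(\eta^2)$. By \eqref{Icoer},
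\[
\bar\eta^2\le C\delta\bar\eta Z+Cs^{-20},
\]
with $C$ independent of $\delta$. As $sZ\lesssim1$, \eqref{ode} applies for small $\delta$ and gives $\eta\lesssim s^{-10}$.

Consider the first bubble and let $d\sigma=\la_1^{-2}dt$, so that $\sigma\sim s$ and $\int^\infty\sigma\,\Mod\,d\sigma<\infty$. The function $Y=\exp\int\gamma_1d\sigma$ is comparable to $1/\la_1$ and solves $Y_{\sigma\sigma}=(m_3+2\gamma_1m_1)Y$. This linear equation has two solutions asymptotic to $1$ and to $\sigma$. So either $Y\sim1$ or $Y\sim\sigma$. The latter would make $t=\int\la_1^2d\sigma$ bounded. Hence $\la_1\sim1$.
\end{proof}

\subsection{Trajectories and exponential decay for $d\le4$}
From now on the hypotheses of Theorem \ref{Thm-II} are in force. By Proposition \ref{Prop-nondeg} and Theorem \ref{Thm-conv}, in all dimensions $\la_k\sim1$, $s\sim t$ and $\int^\infty t\fn\,dt<\infty$. The bounds on $m_4$ and $m_2$ then show that there are $v_k\in\R^d$ with
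\begin{equation}\label{traj}
2\beta_k/\la_k\to v_k,\qquad \alpha_k(t)=v_kt+O(1).
\end{equation}
Since $D\to\infty$, the $v_k$ are distinct and $D\gtrsim t$.

We now \emph{redefine} $\iota=e^{-c_1t}$ and $\eta=\|R\|+\iota$, and use the fixed operator $\cK$ of Lemma \ref{Lem-K}. If $c_1>0$ is small, the finitely many interaction terms met above and below are still $O(\iota^4)$, and $\iota$ varies by a bounded factor on unit intervals. So Lemmas \ref{Lem-mod}, \ref{Lem-win} and Theorem \ref{Thm-act} remain valid. We have $Z=o(1/s)$ and
\begin{equation}\label{basic}
\bar\eta^2\lesssim\bar\eta^\kappa Z+\iota^2 .
\end{equation}

\begin{theorem}\label{Thm-exp}
There is $c>0$ such that $\eta\lesssim e^{-ct}$.
\end{theorem}

For $d\le4$ this follows at once from \eqref{basic} and \eqref{ode}.

\subsection{Exponential decay for $d\ge5$}
In this case $\Mod\lesssim\eta$, and \eqref{basic} gives
\begin{equation}\label{ptw}
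\eta\lesssim t^{-\frac d{2d-4}},\qquad\text{that is,}\qquad\eta^{\frac4d}\lesssim t^{-\frac2{d-2}} .
\end{equation}
Let $t_0$ be large. Time norms are taken over $[t_0,\infty)$, and constants do not depend on $t_0$. Put
\[
2^*=\tfrac{2d}{d-2},\quad y_k=x-v_kt,\quad \cE^2=\frac1{t_0}\int_{t_0}^\infty t\eta^2dt,\quad
\cD h(t)=i\int_t^\infty e^{i(t-t')\Delta}h(t')dt'.
\]
Since $\cE\gtrsim e^{-c_1t_0}$, errors of size $\iota^4$ are negligible in what follows. We shall use $|\na U_k|\lesssim\jp{y_k}^C|U_k|$, $|U_k|\lesssim e^{-c|y_k|}$, and the elementary bounds
\begin{equation}\label{fprime}
\begin{aligned}
|f'(w+z)-f'(w)|&\lesssim\min\{|z|^{\frac4d},|w|^{\frac4d-1}|z|\},\\
|f'(w+z)-f'(w)-f''(w)z|&\lesssim|w|^{\frac4d-1}|z|\min\{1,|z|/|w|\}.
\end{aligned}
\end{equation}

\medskip\noindent\textbf{Step 1. Gain of regularity.} Let
\[
\|g\|_{\mathcal Z}=\|g\|_{L^\infty L^2\cap L^2L^{2^*}}+\sum_k\|\jp{y_k}^{-2}g\|_{L^2H^{1/2}} .
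\]
We use the known estimate
\begin{equation}\label{IK}
\|\cD h\|_{\mathcal Z}\lesssim\|h\|_{L^2L^{2d/(d+2)}} .
\end{equation}
It combines the endpoint Strichartz estimate \cite{KT98}, the endpoint local smoothing estimate of Ionescu and Kenig \cite[Lemma 3]{IK05} (see \cite[Section 3]{DFVV} for the dual form), and Galilean invariance. We claim that
\begin{equation}\label{reg}
\|R\|_{\mathcal Z}+\|\na R\|_{\mathcal Z}\lesssim\|\eta\|_{L^2(t_0,\infty)}\le\cE .
\end{equation}

By \eqref{eq-R}, $|G|\lesssim|R|^{1+4/d}+\sum e^{-c|y_k|}(|R|+\eta)$, and $|R|^{4/d}$ is small in $L^\infty L^{d/2}$. The endpoint Strichartz estimate on $[t_0,t_1]$, with $t_1\to\infty$, gives $R=\cD G$ and the bound on $R$. Let $w=R(\cdot+\mathbf e)-R$ with $|\mathbf e|\le1$. By the first line of \eqref{fprime},
\[
|\cS w|\lesssim(|R|+|R(\cdot+\mathbf e)|)^{\frac4d}|w|+\sum_ke^{-c|y_k|}\big(|w|+|\mathbf e||R|+|\mathbf e|\eta\big).
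\]
By interpolation, $\|e^{-c|y_k|/2}w\|\le\delta\|\jp{y_k}^{-2}w\|_{H^{1/2}}+C_\delta\|w\|_{H^{-1}}$, and $\|w\|_{H^{-1}}\le|\mathbf e|\eta$. Since $\|w\|_{\mathcal Z}$ is finite, \eqref{IK} gives $\|w\|_{\mathcal Z}\lesssim|\mathbf e|\|\eta\|_{L^2}$. This proves \eqref{reg}, and also shows that $G,\na G\in L^2L^{2d/(d+2)}$.

\medskip\noindent\textbf{Step 2. Decoupling of the channels.} Fix a small $r_0>0$ and a smooth partition of unity $\sum\chi_k^0=1$, with $\chi_k^0=1$ on $B(v_k,3r_0)$ and $\na\chi_k^0$ compactly supported. Set
\[
\chi_k=\chi_k^0(x/t),\qquad G_k=\chi_kG,\qquad R_k=\cD G_k .
\]
Then $R=\sum R_k$ and $\|R_k(t)\|_{H^1}\to0$. We claim that, for some $\delta_0>0$ and all $j\ne k$,
\begin{gather}
\Big|\int_{t_0}^\infty(iG_k,R_j)dt\Big|+\Big|\int_{t_0}^\infty(i\na G_k,\na R_j)dt\Big|\lesssim t_0^{-1-\delta_0}\cE^2,\label{dec1}\\
\int_{t_0}^{2t_0}\|e^{-c|y_k|}R_j\|^2dt\lesssim t_0^{-\delta_0}\cE^2 .\label{dec2}
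\end{gather}

We use the exponents $b=\frac12-\frac1d$, $q$ and the norms $\mathcal Y,\mathcal Y'$ of Lemma \ref{Lem-W}, with $\epsilon$ small depending on $d$. Write $G_k=g_k+h_k$ with $g_k=\chi_k(\Psi_k-f'(U_k)R)$. Apply \eqref{reg} from each time $2^jt_0$ and sum. This gives
\begin{equation}\label{gk}
\|(t/t_0)^\epsilon\jp{y_k}^{d+2}(g_k,\na g_k)\|_{L^2H^{1/2}}\lesssim\cE,\qquad
\|(g_k,\na g_k)\|_{\mathcal Y'}\lesssim t_0^{-b+\epsilon}\cE .
\end{equation}
The second bound follows from the first, because the weight in $\mathcal Y'$ obeys $\mathsf w\lesssim\jp{y_k}/t_0$.

On the support of $\chi_k$ the other bubbles are exponentially small. So \eqref{fprime} yields
\[
|h_k|+|\na h_k|\lesssim\mathsf v\,(|R|+|\na R|+\mathsf r)+\mathsf r,\qquad
\mathsf v=|R|^{\frac4d}+|R|^{\frac4d(1-\epsilon)}+\mathsf r,\quad \mathsf r=\iota^4\sum_je^{-c|y_j|}.
\]
Let $\frac1r=\frac1{q'}-\frac1q=\frac{2(1-\epsilon)}d$. By the Gagliardo--Nirenberg inequality, \eqref{reg} and \eqref{ptw},
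\[
\|\mathsf v(t)\|_{L^r}\lesssim\eta^{\frac4d-2\epsilon}\lesssim t^{-\frac2{d-2}+2\epsilon}.
\]
Thus $\|(h_k,\na h_k)\|_{\mathcal Y'}\lesssim t_0^{-\frac2{d-2}+4\epsilon}\|(R,\na R)\|_{\mathcal Y}$, up to a negligible term. The last norm is finite, by \eqref{reg} and H\"older's inequality. By \eqref{W1} and absorption it is $O(t_0^{-b+\epsilon}\cE)$, and so
\begin{equation}\label{hk}
\|(h_k,\na h_k)\|_{\mathcal Y'}\lesssim t_0^{-b-\frac2{d-2}+5\epsilon}\cE .
\end{equation}
Now \eqref{dec2} follows from \eqref{W2}. The same estimate bounds every term in \eqref{dec1} which involves $h_k$ or $h_j$ by $Ct_0^{-1+\frac2d-\frac2{d-2}+6\epsilon}\cE^2$, which is sufficient.

It remains to bound $\int(i\phi,\cD\psi)dt$, where $(\phi,\psi)=(g_k,g_j)$ or $(\partial_lg_k,\partial_lg_j)$. Let $M=t_0^{9/20}$. Write $\phi=\phi^{lo}+\phi^{hi}$, where $\phi^{lo}$ is a mollification at scale $1/M$ with compactly supported kernel, and likewise for $\psi$. By \eqref{gk}, in the same weighted spaces, the high parts are $O(M^{-1/2}\cE)$ in $L^2L^2$, and the low parts are $O(M^{n-1/2}\cE)$ in $L^2H^n$, $n=1,2$. By \eqref{W2} and $\frac2d\le\frac25$, the high--high term is at most
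\[
CM^{-1}t_0^{-2b+2\epsilon}\cE^2\le Ct_0^{-\frac{21}{20}+2\epsilon}\cE^2 .
\]

For the other terms we use, for $t'=t+\tau\ge t\ge t_0$ and $n=1,2$,
\begin{equation}\label{disp}
|(\phi_0,e^{-i\tau\Delta}\psi_0)|\lesssim t_0^{-n}\jp\tau^{n-\frac d2}\|\jp{x-v_kt}^{d+2}\phi_0\|\,\|\jp{x-v_jt'}^{d+2}\psi_0\|_{H^n},
\end{equation}
and the same bound with the derivatives on $\phi_0$. For $\tau\ge ct_0$ this is the dispersive estimate. For $\tau\le ct_0$ we have $t_0\lesssim|x-v_kt|+|x-v_jt'|$. We insert the $n$-th power of this inequality and commute $x-v_jt'$ with the propagator, each commutator being a multiple of $\tau\na$. Then we apply the dispersive estimate if $\tau\ge1$, and unitarity otherwise. By \eqref{disp} and Young's inequality, each term with a low part is at most
\[
C\cE^2M^{-\frac12}\int_0^\infty\jp\tau^{-\frac52}\min_{n=1,2}\Big(\frac{M\jp\tau}{t_0}\Big)^nd\tau
\lesssim Mt_0^{-\frac32}\cE^2=t_0^{-\frac{21}{20}}\cE^2 .
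\]
This proves \eqref{dec1}.

\medskip\noindent\textbf{Step 3. Mass and energy of a channel.} Fix $k$. By Galilean invariance we may assume $v_k=0$, so that $\beta_k,\gamma_k\to0$. Let $R'=R-R_k$ and
\begin{align*}
\mathsf M&=(U_k,R)+\tfrac12\|R_k\|^2,\\
\mathsf E&=\tfrac12\|\na U_k\|^2+(\na U_k,\na R)+\tfrac12\|\na R_k\|^2-\int\chi_kF(u).
\end{align*}
Both tend to zero as $t\to\infty$. For $H\in\{1,-\Delta\}$, the derivative of $\frac12(HU_k,U_k)+(HU_k,R)+\frac12(HR_k,R_k)$ is
\[
-(i\cS U_k,H(U_k+R))-(iG,HU_k)-(iG_k,HR_k).
\]
Up to exponentially small errors, $G$ may be replaced here by $G_k$, the sum $\cS U_k+G_k$ equals $-\chi_kf(u)$, and $U_k+R=u$ on the support of $\chi_k$. So this derivative is $(i\chi_kf(u),Hu)+(iG_k,HR')$, up to negligible terms.

The first product vanishes for $H=1$. For $H=-\Delta$ it equals
\[
(\chi_kf(u),\partial_tu)=\frac d{dt}\int\chi_kF(u)-\int\partial_t\chi_k\,F(u).
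\]
These identities are justified by mollification, since $u\in C(H^1)$ and $\na u\in L^2_{loc}L^{2^*}$. The function $\partial_t\chi_k=O(1/t)$ is supported away from all the bubbles, and
\begin{equation}\label{Rp}
\int_{t_0}^\infty\|R\|_{L^p}^pdt\lesssim\sup_{t\ge t_0}\eta^{\frac4d}\,\|R\|^2_{L^2L^{2^*}}\lesssim t_0^{-\frac2{d-2}}\cE^2 .
\end{equation}
Apply \eqref{dec1} with initial time $t\ge t_0$, and decrease $\delta_0$ if necessary. We obtain
\begin{equation}\label{ME}
|\mathsf M(t)|+|\mathsf E(t)|\lesssim t_0^{-1-\delta_0}\cE^2,\qquad t\ge t_0 .
\end{equation}

On the other hand, Taylor's formula gives
\begin{align*}
\mathsf E+\la_k^{-2}\mathsf M={}&E(U_k)+(-\Delta U_k+\la_k^{-2}U_k-f(U_k),R)\\
&+\tfrac12\big(\|\na R_k\|^2+\la_k^{-2}\|R_k\|^2-(f'(U_k)R,R)\big)+O(\|R\|_{L^p}^p+\iota^4).
\end{align*}
Here $\la_k^2E(U_k)=\frac12|\beta_k|^2\|Q\|^2+\frac18\gamma_k^2\|yQ\|^2$, and
\[
-\Delta U_k+\la_k^{-2}U_k-f(U_k)=\la_k^{-2}\cT_k\big(|\beta_k-\tfrac{\gamma_k}2y|^2Q-2i\beta_k\cdot\na Q+i\gamma_k\Lambda Q\big).
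\]
By \eqref{orth}, the linear term is $\la_k^{-2}|\beta_k|^2a_k+O(\iota^4)$. So the first line of the expansion is at least $-C\iota^4$.

In the second line substitute $R=R_k+R'$. The scalar products of $R_k$ with $\cT_k\psi$, $\psi\in\mathcal O\cup\{Q\}$, are $O(\|e^{-c|y_k|}R'\|+|\mathsf M|+\|R_k\|^2+\iota^4)$, by \eqref{orth} and the definition of $\mathsf M$. Since $\beta_k,\gamma_k\to0$, \eqref{coer} yields
\[
\|R_k\|^2\lesssim|\mathsf E|+|\mathsf M|+\|e^{-c|y_k|}R'\|^2+\|R\|_{L^p}^p+\iota^4 .
\]
Integrate over $[t_0,2t_0]$, use \eqref{dec2}, \eqref{Rp} and \eqref{ME}, and sum over $k$. For $\mathcal H(t_0)=\int_{t_0}^\infty t\eta^2dt$ we get
\[
\mathcal H(t_0)-\mathcal H(2t_0)\le Ct_0^{-\delta_0}\mathcal H(t_0)+Ce^{-c_1t_0}.
\]
Summing over the times $2^jt_0$ gives $\mathcal H(t_0)\le Ct_0^{-\delta_0}\mathcal H(t_0)+Ce^{-c_1t_0}$. So $\mathcal H$ decays exponentially, and by Lemma \ref{Lem-win} so does $\eta$. Theorem \ref{Thm-exp} is proved.\qed

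\section{Proof of main results}\label{S5}

\subsection{Proof of Proposition \ref{Prop-Merle}}
We first show that for every $\delta>0$ there are $\tau,\epsilon_0,C>0$ with the following property. Let $t$ be large, $J=[t,t+\tau]$, and let $w\in C(J;L^2)\cap L^p(J\times\R^d)$ satisfy
\[
\Big|\cS w+\sum_kf'(W_k)w\Big|\le\mathsf v|w|+|h|,\qquad\|\mathsf v\|_{L^{(d+2)/2}(J\times\R^d)}\le\epsilon_0 .
\]
Then, with $\|h\|_*$ the norm in $L^1(J;L^2)+L^{p'}(J\times\R^d)$,
\begin{equation}\label{back}
\|w(t)\|\le e^{\delta\tau}\|w(t+\tau)\|+C\|h\|_*,\qquad
\|w\|_{L^\infty L^2\cap L^p_{t,x}}\le C(\|w(t+\tau)\|+\|h\|_*).
\end{equation}

By the Strichartz estimates, it suffices to prove $\|w(t)\|\le C\tau^3\|w(t+\tau)\|$ when $\mathsf v=h=0$ and $t$ is large, with $C$ independent of $\tau\ge1$. Let $w_0$ be the free wave with the same final value as $w$. Let $w_0+w_k$ be the solution with this final value and the single potential $f'(W_k)$. By Lemma \ref{Lem-K}, $\|w_k\|\lesssim\tau^3\|w(t+\tau)\|$. In the frame of $W_k$, the map $w(t+\tau)\mapsto w_k\in C(J;L^2)$ does not depend on $t$, and it is compact by local smoothing. So for $j\ne k$ we have $\|f'(W_j)w_k\|_{L^1L^2}=o(1)\|w(t+\tau)\|$ as $t\to\infty$. Hence $w=w_0+\sum w_k$ up to $o(1)\|w(t+\tau)\|$, which proves \eqref{back}.

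Note that $f'(W+R)-\sum f'(W_k)$ is small in $L^{(d+2)/2}(J\times\R^d)$ when $t$ is large and $R$ is small in $L^p(J\times\R^d)$. Also $\|\jp x(f(W)-\sum f(W_k))\|\lesssim e^{-ct}$. Take $\delta<c$, and let $u_n$ be the solution with $u_n(n\tau)=W(n\tau)$. Backward induction with \eqref{back} and a continuity argument show that $u_n$ exists on $[T_1,n\tau]$, with $T_1$ fixed, and that $u_n-W=O(e^{-ct})$ in $L^\infty L^2\cap L^p_{t,x}$ on each $J$. By \eqref{back} again, $u_{n+1}-u_n=O(e^{(\delta-c)n\tau})$ in these norms. The limit is $u_W$.

Let $R=u_W-W$. The difference $w=R(\cdot+\mathbf e)-R$ satisfies the hypothesis of \eqref{back} with $\|h\|_*\lesssim|\mathbf e|e^{-c't}$, and it decays exponentially. Iterating \eqref{back} up to infinity, with $\delta$ small, gives $\|\na R\|\lesssim e^{-c't}$. The same argument for $w=\jp xR/(1+n^{-1}\jp x)$, uniformly in $n$, gives the exponential decay of $\|xR\|$.

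Finally, if $u$ converges exponentially to $W$ in $L^2$, then $u-W$ is small in $L^p(J\times\R^d)$ by the Strichartz estimates. So \eqref{back} applies to $w=u-u_W$ with $h=0$ and arbitrarily small $\delta$. As $w$ decays exponentially, $w=0$.\qed

\subsection{Proof of Theorems \ref{Thm-I} and \ref{Thm-II}}
In the setting of Theorem \ref{Thm-II}, Theorem \ref{Thm-exp} and Lemmas \ref{Lem-mod}, \ref{Lem-win} give $\int_t^\infty\Mod\lesssim e^{-ct}$. Recall that $\la_k\sim1$ and $\gamma_k\to0$. We integrate in turn the equations for $\gamma_k/\la_k$, $\la_k$, $\beta_k/\la_k$, $\alpha_k$ and $\theta_k$. With exponentially small errors,
\[
\gamma_k=0,\quad\la_k=\omega_k,\quad\beta_k=\tfrac12\omega_kv_k,\quad\alpha_k=v_kt+\xi_k,\quad\theta_k=(\omega_k^{-2}+\tfrac14|v_k|^2)t+\mathrm{const}
\]
for some $\omega_k>0$ and $\xi_k$. So $u$ converges exponentially in $L^2$ to a sum $W$ of solitary waves with distinct speeds. By Proposition \ref{Prop-Merle}, $u=u_W$.

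Let now $v$ be as in Theorem \ref{Thm-I}, with scales $\la_k^v(\tau)$ and centers $\alpha_k^v(\tau)$. Put $u=P_T^{-1}v$ and $t=1/(T-\tau)$. Each bubble of $v$ becomes a function $\cT_kQ$ with $\la_k=t\la_k^v$, $\alpha_k=t\alpha_k^v$ and $\gamma_k=-\la_k^2/t$. By Lemma \ref{Lem-win} in Case (I), $\la_k^2/t=(\la_k^v)^2/(T-\tau)\to0$. So $u$ satisfies \eqref{pure}. Moreover $D\gtrsim t/\la_1\to\infty$ and $\log t+|\log\la_1|\lesssim\log(t/\la_1)$, which gives \eqref{sep}. The extra hypotheses for $d\ge5$ correspond to each other. Theorem \ref{Thm-II} therefore applies to $u$.\qed

\subsection{Proof of the corollaries}
For Corollary \ref{Cor-uniq}, existence is given by Proposition \ref{Prop-Merle}. If $\|u-W\|\to0$, Theorem \ref{Thm-II} gives $u=u_{W'}$ for some $W'$, and $\|W-W'\|\to0$. Comparing speeds, then profiles, then phases, we see that $W'=W$. The statement for $v$ follows because $P_T$ is an isometry of $L^2$ at each time.

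For Corollary \ref{Cor-H1}, concentration implies $\nu(t):=\|\na v(t)\|\to\infty$. Take smooth functions with $\sum_{k=0}^K\chi_k^2=1$, such that for $k\ge1$, $\chi_k=1$ near $x_k$ and $\chi_k$ is supported in $B(x_k,r)$. The mass of $v$ away from the $x_k$ tends to zero. By the Gagliardo--Nirenberg inequality,
\[
\sum_{k=0}^KE(\chi_kv)=E(v)+o(\nu^2)=o(\nu^2).
\]
The sharp inequality $E(g)\ge\frac12(1-(\|g\|/\|Q\|)^{4/d})\|\na g\|^2$ shows that each term is at least $-o(\nu^2)$. So each term is $o(\nu^2)$, and $\|\na(\chi_0v)\|=o(\nu)$. This holds for cut-offs with arbitrarily small supports. The comparability assumption thus gives $\|\na(\chi_kv)\|\sim\nu$ for $k\ge1$.

Recall that if $\|g_n\|\to\|Q\|$, $\|\na g_n\|=\|\na Q\|$ and $E(g_n)\to0$, then $g_n\to Q$ in $H^1$ up to translations and phases \cite{W86}. Hence \eqref{pure} holds with $\beta_k=0$ and $\la_k=\|\na Q\|/\|\na(\chi_kv)\|\sim1/\nu$, and concentration forces $\alpha_k\to x_k$. Theorem \ref{Thm-I} concludes the proof.\qed

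\section{Appendix}

\subsection{The linearized flow in $L^2$}
We write $g(s)=e^{s\cL}g$. By local smoothing and Rellich's theorem, the map $g\mapsto e^{-c|y|}g(\cdot)$ is compact from $L^2$ to $L^2([0,1]\times\R^d)$.

\begin{lemma}\label{Lem-K}
There is an admissible operator $\cK$. Consequently $e^{s\cL}$ is an orthogonal group on $X$ for the equivalent scalar product $(\cA\cdot,\cdot)$, and $\|e^{s\cL}\|_{L^2\to L^2}\lesssim\jp s^3$.
\end{lemma}

\begin{proof}
Let $\cL_0=i(\Delta-1)$ and $\zeta\in\R$. The operator $\zeta-\cL:H^2\to L^2$ is a compact perturbation of the isomorphism $\zeta-\cL_0$, so its restriction to $X$ is Fredholm of index zero. This restriction is injective by \eqref{coer}, because $\cL g=\zeta g$ implies $(Lg,g)=0$. Let $\mathcal G_\zeta=(\zeta-\cL)^{-1}\Pi$ and $\mathcal G^0_\zeta=(\zeta-\cL_0)^{-1}$. Then
\[
\mathcal G_\zeta=\mathcal G^0_\zeta\Pi+\mathcal G^0_\zeta\,iV\mathcal G_\zeta,\qquad\|\mathcal G_\zeta\|_{L^2\to L^2}\lesssim\jp\zeta^{-1}.
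\]
For small $c$, the norm of $e^{c\jp y}\mathcal G^0_\zeta e^{-c\jp y}:L^2\to H^{3/2}$ is $O(\jp\zeta^{-1/4})$. Therefore the strong limit
\[
\mathcal J=\lim_{n\to\infty}\frac1\pi\int_{-n}^n\mathcal G_\zeta\,d\zeta=-i\Pi+\frac1\pi\int_\R\mathcal G^0_\zeta\,iV\mathcal G_\zeta\,d\zeta
\]
exists on $L^2$. Set $\cA=i\mathcal J$ and $\cK=\cA-1$. Then $e^{c\jp y}\cK:L^2\to H^{3/2}$ is bounded.

On $X\cap H^1$, with the scalar product $(L\cdot,\cdot)$, the operator $\cL$ is skew-symmetric. By the above it is skew-adjoint and invertible. The spectral theorem gives $\mathcal J=\cL|\cL|^{-1}\Pi$ on $H^1$. Thus $\mathcal J^2=-\Pi$ and, since $iX\perp\cN$,
\[
(\cA g,h)=(L|\cL|^{-1}\Pi g,\Pi h),\qquad g,h\in H^1 .
\]
So $\cA$ is symmetric and nonnegative, and (b) holds. Property (a) follows by interpolation between the bound on $e^{c\jp y}\cK$ and the $L^2$ bound on its adjoint. Finally $\|\Pi g\|=\|\mathcal J^2g\|\lesssim\|\cA g\|\lesssim(\cA g,g)^{1/2}$, which is (c).
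\end{proof}

In the rest of this subsection, orthogonality in $X$ refers to this $\cA$. For $\nu>0$ let $X_\nu=\ker(\cL^2+\nu^2)\subset X$. Elements of $X_\nu$ lie in every $H^n$, satisfy $Lg=\nu\cA g$, and have periodic orbits. Denoting by $\oint$ the mean over a period, we have the virial identities
\begin{equation}\label{vir}
\oint\Big(\|\na g(s)\|^2+\tfrac12((y\cdot\na V)g(s),g(s))\Big)=0,\qquad
\oint\big(\|g(s)\|^2-\cQ(g(s))\big)=(Lg,g).
\end{equation}
The second is a restatement of the first, which follows from the usual dilation argument. Namely, $g^r(s,y)=g(s,ry)$ solves $i\partial_sg^r=L^rg^r$ with $L^r=-r^{-2}\Delta+1-V(ry)$. Hence $\oint((L^r-L)g^r,g)=0$. Divide by $r-1$ and let $r\to1$.

\begin{lemma}\label{Lem-avg}
There are $c_0\in(0,\frac12)$ and $A_0>0$ such that, for $g\in X$ and $A\ge A_0$,
\[
\int_0^A\cQ(g(s))ds\le(1-2c_0)\int_0^A\|g(s)\|^2ds.
\]
\end{lemma}

\begin{proof}
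The form $\int_0^1(\|g(s)\|^2-\cQ(g(s)))ds$ is represented on $X$, with respect to $(\cA\cdot,\cdot)$, by $1+\mathcal B$ with $\mathcal B$ compact. The means $A^{-1}\int_0^Ae^{-s\cL}\mathcal Be^{s\cL}ds$ converge in norm to a compact symmetric operator $\bar{\mathcal B}$ which commutes with the group. This is the mean ergodic theorem if $\mathcal B$ is Hilbert--Schmidt, and follows by approximation in general.

If $1+\bar{\mathcal B}$ were not positive definite, its nonpositive spectral subspace would be nontrivial, finite dimensional and invariant. It would then contain a nonzero element of some $X_\nu$, contrary to \eqref{vir} and \eqref{coer}. Hence $\int_0^A(\|g(s)\|^2-\cQ(g(s)))ds\ge(cA-C)\|g\|^2$. The lemma follows since $\|g(s)\|\sim\|g\|$.
\end{proof}

\begin{lemma}\label{Lem-Kdelta}
Let $d\le4$. For every $\delta\in(0,1)$ there are $A_\delta>0$ and an admissible operator $\cK_\delta=\cA_\delta-1$ such that
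\[
\Big|\int_0^A\big(\cA_\delta g(s),iN_2(g(s))\big)ds\Big|\le C\delta A\|g\|^3,\qquad g\in X,\ A\ge A_\delta .
\]
The constants $C$ and $c_{\cK_\delta}$ do not depend on $\delta$.
\end{lemma}

\begin{proof}
\emph{The eigenvalues.} Let $g\in X_\nu$ with $(\cA g,g)=1$, so that $\nu=(Lg,g)$. By \eqref{coer} and \eqref{vir}, $\nu\sim1$. The orbits of an orthonormal sequence of such vectors are bounded in $H^1$ and tend weakly to zero. So all localized terms tend to zero, \eqref{vir} gives $\oint\|\na g(s)\|^2\to0$, and $\nu\to1$. Hence the sum of the $X_\nu$ with $|\nu-1|>\delta$ is finite dimensional.

Its elements decay exponentially in $H^1$. Indeed, $g(s)=e^{-i\nu s}\phi_++e^{i\nu s}\phi_-$, where $(-\Delta+1\mp\nu)\phi_\pm=h_\pm$ and $e^{c|y|}h_\pm\in L^2$. If $1\mp\nu>0$, the decay is standard. If $\nu>1$, we use Agmon's division argument. The function $\hat h_+$ is holomorphic in a strip, and vanishes on the real sphere $|\xi|^2=\nu-1$ because $\hat\phi_+\in L^2$. So $\hat h_+/(\xi\cdot\xi+1-\nu)$ is holomorphic in a smaller strip, and the Paley--Wiener theorem applies.

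\emph{The operator.} With $P_\nu$ the orthogonal projection onto $X_\nu$, set
\[
\cA_\delta=\cA+\sum_{|\nu-1|>\delta}(\nu-1)\cA P_\nu\Pi .
\]
Each $\cA P_\nu\Pi$ is a finite sum of operators $(\cdot,\cA e)\cA e$ with $e\in X_\nu$. So $\cK_\delta$ is admissible, and $c_{\cK_\delta}$ is uniform because $\nu\sim1$.

\emph{The average.} Let $\|g\|=1$, and write $g=g_p+g_c$, where $g_p$ lies in the closed span of all the $X_\nu$ and $g_c$ is orthogonal to it. Put $\mathcal C(g)=(\cA_\delta g,iN_2(g))$. Since the $\nu$ are bounded, $g_p(s)$ is bounded in $H^4$. By construction $\|(\cA_\delta-L)g_p(s)\|\lesssim\delta$. Therefore
\[
\mathcal C(g_p(s))=(\cL g_p,N_2(g_p))+O(\delta)=\tfrac13\tfrac d{ds}(g_p,N_2(g_p))+O(\delta),
\]
and its mean over $[0,A]$ is $O(\delta+1/A)$.

By the RAGE theorem \cite[Theorem XI.115]{RS79}, the means over $[0,A]$ of $\|Vg_c(s)\|$ and $\|\cK_\delta g_c(s)\|_{L^p}$ tend to zero as $A\to\infty$, uniformly in $g$. Split $[0,A]$ into $o(A)$ intervals on which $\int\|Vg_c\|\le1$. Strichartz's inequality on each of them gives $\int_0^A\|g_c\|_{L^p}^p=o(A)$. Since $|N_2(g)|\lesssim Q^{4/d-1}|g|^2$ and $p\ge3$,
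\[
|\mathcal C(g)-\mathcal C(g_p)|\lesssim_\delta(\|g_c\|_{L^p}+\|\cK_\delta g_c\|_{L^p})(1+\|g_c\|_{L^p})^2 .
\]
The mean of the right-hand side tends to zero, which completes the proof.
\end{proof}

\subsection{A weighted estimate for the free flow}
Let $d\ge5$, $b=\frac12-\frac1d$, and define $q$ by $d(\frac12-\frac1q)=1-\epsilon$, where $\epsilon>0$ is small. Note that $1/q>b$. Let the balls $B(v_k,3r_0)$ be disjoint. For $t\ge t_0\gg1$ set
\begin{gather*}
\mathsf w=\min\Big\{1,\ t_0^{-1}+\min_k|x/t-v_k|\Big\},\qquad
\Omega_k=\{(t,x):|x/t-v_j|\ge2r_0\text{ for all }j\ne k\},\\
\|g\|_{\mathcal Y}=\|t^{-\epsilon}\mathsf w^bg\|_{L^2(t_0,\infty;L^q)},\qquad
\|h\|_{\mathcal Y'}=\|t^{\epsilon}\mathsf w^bh\|_{L^2(t_0,\infty;L^{q'})}.
\end{gather*}

\begin{lemma}\label{Lem-W}
Uniformly in $t_0$, and for $j\ne k$,
\begin{gather}
\|\cD h\|_{\mathcal Y}\lesssim\|h\|_{\mathcal Y'},\label{W1}\\
\|\mathsf w^{-2b}1_{\Omega_k}\cD(1_{\Omega_j}h)\|_{\mathcal Y}\lesssim\|h\|_{\mathcal Y'}.\label{W2}
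\end{gather}
In particular, $|\int(h_1,\cD h_2)dt|\lesssim\|h_1\|_{\mathcal Y'}\|h_2\|_{\mathcal Y'}$ if $h_1$ is supported in $\Omega_k$ and $h_2$ in $\Omega_j$.
\end{lemma}

\begin{proof}
Apply the pseudo-conformal change of variables $(t,x)\mapsto(1/t,x/t)$. The time interval becomes $(0,1/t_0]$, and $\cD$ becomes the Duhamel operator $\cD_0$ from time $0$. The factors $t^{\pm\epsilon}$ disappear, and $\mathsf w$ and $\Omega_k$ no longer depend on time.

Let $E_1,E_2\subset\R^d$ be at distance at least $l>0$, with $E_i$ contained in a ball of radius $r_i\le\infty$. Put $\mu_i=\min\{1,r_i/l\}$. For sets which are not separated, put $\mu_1=\mu_2=1$. We claim that
\begin{equation}\label{block}
\|1_{E_1}\cD_01_{E_2}\|_{L^2L^{q'}\to L^2L^q}\lesssim t_0^{-\epsilon}(\mu_1\mu_2)^{1/q}.
\end{equation}

As in \cite{KT98}, decompose $\{t'<t\}$ into Whitney squares $J_1\times J_2$ of dyadic side $\tau\le1/t_0$, at distance comparable to $\tau$ from the diagonal. The piece of the operator given by one square has norm $O(\tau^{1-d/2})$ from $L^2L^1$ to $L^2L^\infty$. We show that its norm on $L^2L^2$ is $O(\tau(\mu_1\mu_2)^{1/2})$. This is trivial if $\mu_1=\mu_2=1$.

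Otherwise let $h_i$ have norm $1$ in $L^2(J_i\times E_i)$, and put $\phi_i=\int e^{-it\Delta}h_i\,dt$. We split $(\phi_1,\phi_2)$ smoothly at frequency $M=cl/\tau$. Kato's smoothing estimate and the trivial bound give
\[
\|1_{|\xi|\ge M}\hat\phi_i\|\lesssim\min\{\tau,r_i/M\}^{1/2}\lesssim(\tau\mu_i)^{1/2},
\]
which handles the high frequencies. For small $c$, non-stationary phase bounds the kernel of the low frequency propagator by $CM^d(1+M|x|)^{-d-1}$ for $|x|\ge l$. This bound has integral $O(1)$ and is $O(l^{-d})$ there. By Schur's test the low frequencies contribute $O(\tau(\mu_1\mu_2)^{d/2})$.

By interpolation, each piece has norm $O(\tau^\epsilon(\mu_1\mu_2)^{1/q})$ from $L^2L^{q'}$ to $L^2L^q$. Summing over squares of the same size by the Cauchy--Schwarz inequality, and then over $\tau$, we obtain \eqref{block}.

Now partition each ball $B(v_k,r_0)$ into a ball of radius comparable to $1/t_0$ and dyadic annuli, and keep the complement of these balls as one more piece. There are $O(\log t_0)$ pieces. Take two of them, $E_1$ and $E_2$, with $\mathsf w\sim w_i$ on $E_i$.

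If $w_2\ll w_1$, their distance is $\gtrsim w_1$ and $\mu_2\lesssim w_2/w_1$. So in all cases the right-hand side of \eqref{block} is $O(t_0^{-\epsilon}(w_2/w_1)^b)$. This gives \eqref{W1}, since $t_0^{-\epsilon}\log^2t_0\lesssim1$. For \eqref{W2}, intersect $E_1$ with $\Omega_k$ and $E_2$ with $\Omega_j$. Unless both are parts of the outer piece, their distance is at least $r_0$. So $\mu_i\lesssim w_i$, and \eqref{block} gives the required bound $O(t_0^{-\epsilon}(w_1w_2)^b)$.
\end{proof}

\end{document}
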